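# The smoothed complexity of local Max-Cut jumps at two flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that 2-FLIP for Max-Cut and SWAP for graph bisection have smoothed complexity $2^{\Omega(n^{1/3})}$ on general graphs, for every pivot rule and with noise of constant size. The same holds for $k$-FLIP for every fixed $k\ge2$. This settles the two-flip case and answers a question of Michel and Scott about greedy 3-FLIP. The construction is a noise-resistant version of a doubling chain of Ferraioli, Goldberg and Ventre. In contrast, we improve the upper bound for single flips on general graphs from $\phi n^{O(\sqrt{\log n})}$ to $\phi n^{O(\log\log n)}$.

## 1. Introduction

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree $\Delta\ge1$. A cut $x\in\{0,1\}^V$ has weight
$$F(x)=\sum_{uv\in E}w_{uv}(x_u+x_v-2x_ux_v).$$
The algorithm *$k$-FLIP* repeatedly moves at most $k$ vertices across the cut so that $F$ strictly increases, until this is impossible. *FLIP* is 1-FLIP. *SWAP* starts from a balanced cut and exchanges two vertices on opposite sides in each step. Negating the weights gives its minimization version. A *pivot rule* chooses among the improving moves.

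In the smoothed model the graph is arbitrary, and the edge weights are independent random variables in $[-1,1]$ with densities at most $\phi$. Running time is measured from the worst initial cut. Logarithms are to base 2.

### Previous results

**One flip.** On general graphs, Etscheid and Röglin [7] proved the bound $\phi n^{O(\log n)}$. The best previous bound is $\phi n^{O(\sqrt{\log n})}$, due to Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang [5]. Polynomial bounds were known for complete graphs [2, 3], for degree $O(\log n)$ [6], and for arboricity $\log^{1-\Omega(1)}n$ [11].

**Two flips.** Chen, Guo, Vlatakis-Gkaragkounis and Yannakakis [4] proved the bound $\phi n^{O(\log^{10}n)}$ for SWAP on complete graphs. They proved the same for 2-FLIP, provided it never moves a pair when moving one of the two vertices is better. For general graphs, neither a quasi-polynomial upper bound nor a superpolynomial lower bound was known.

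**Three flips.** Michel and Scott [10] constructed smoothed instances in which *some* execution of 3-FLIP, even from a random cut, takes $2^{\Omega(\sqrt n)}$ steps. Their execution makes deliberately poor moves. They left open whether 3-FLIP is efficient under better pivot rules, such as the greedy rule.

### New results

**Theorem 1.** Fix $k\ge2$. For all large $m$ there is a graph with $O_k(m^3)$ vertices and maximum degree $O_k(m)$, with independent edge weights that are uniform on subintervals of $[-1,1]$ and have density $\phi=20k$, such that the following holds with probability at least $1-2^{-m}$. There is a balanced cut from which **every** execution of $k$-FLIP, and every execution of SWAP, takes at least $2^m/8^k$ steps.

So these algorithms have smoothed complexity $2^{\Omega(n^{1/3})}$ under every pivot rule, and the bounds of [4] do not extend to general graphs.

**Theorem 2.** Let $\tau$ be the maximum length of an execution of FLIP, over all initial cuts and pivot rules. On every graph,
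$$\mathbb E\,\tau\le \phi\, n^{9}(2\Delta)^{O(\log\log n)}.$$
In particular $\mathbb E\,\tau\le\phi n^{O(\log\log n)}$ always, and $\mathbb E\,\tau\le\phi n^{O(1)}$ when $\Delta\le n^{O(1/\log\log n)}$.

Whether FLIP has polynomial smoothed complexity on all graphs remains open.

### The idea of the lower bound

Ferraioli, Goldberg and Ventre [8, §3.3] obtain exponentially long best-response sequences in opinion games from a chain of gadgets. One cycle of a gadget drives two cycles of the next, and the weights shrink by a factor of about 8 per gadget. Noise destroys such tiny weights.

We keep this chain, but realize each tiny weight as a nearly cancelling sum of noisy edges that are met one after another. Vertex fields, the analogue of the players' beliefs in [8], absorb the partial sums. We set the fields by subset sums of edges to stationary neighbours, an idea from [10]. Heavy edges forbid all unintended moves. Their noise is harmless, because their quadratic terms vanish along the intended trajectory.

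Sections 2 and 3 are independent of each other.

## 2. Proof of Theorem 1

### 2.1 Subset sums

The following lemma and its proof are a variant of Lueker's [9]. We also need bounded partial sums.

**Lemma 3.** There is a positive integer $c_0$ with the following property. Let $r\ge1$ be an integer, let $\ell=c_0r$, and let $X_1,\dots,X_\ell$ be independent and uniform on $[-1,1]$. With probability at least $1-2^{-r}$, every $z\in[-\frac12,\frac12]$ is within $2^{-r}$ of the sum of a subsequence whose partial sums all lie in $[-1,1]$.

*Proof.* Put $U=[-\frac12,\frac12]$ and $\eta=2^{-r-1}$. Define
$$A_0=[-\eta,\eta],\qquad A_j=A_{j-1}\cup\big((A_{j-1}+X_j)\cap U\big).$$
Every point of $A_\ell$ is within $\eta$ of the sum of a subsequence whose partial sums have absolute value at most $\frac12+\eta$.

Let $a_j$ be the measure of $A_j$, and condition on $X_1,\dots,X_{j-1}$. Each point of $U\setminus A_{j-1}$ enters $A_j$ with probability $a_{j-1}/2$. Hence $a_j/a_{j-1}-1$ lies in $[0,1]$ and has mean $(1-a_{j-1})/2$.

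Fix $z\in U$. Call step $j$ a success if $a_j\ge\frac98a_{j-1}$ or $z\in A_j$. The first alternative has conditional probability at least $\frac18$ when $a_{j-1}\le\frac12$. The second has conditional probability at least $\frac14$ otherwise. So the number of successes stochastically dominates $\mathrm{Bin}(\ell,\frac18)$.

Since $a_0=2^{-r}$ and $(9/8)^6>2$, the first alternative occurs fewer than $6r$ times. For large $c_0$, Chernoff's bound therefore gives $\Pr[z\notin A_\ell]\le2^{-2r}$. Take a union bound over an $\eta$-net of $U$ with $2^r$ points. ∎

From now on $m$ is large in terms of $k$, and
$$\delta=\frac1{40k},\qquad r=4m,\qquad \ell=c_0r,\qquad M=4\ell .$$

### 2.2 A chain of wheels

In this subsection intervals consist of integers. For $t=2Mq+a\ge 0$ with $0\le a<2M$, define
$$\psi(t)=4Mq+4\min(a,M),\qquad 
\sigma(t)=\begin{cases}a&\text{if }a<M,\\ t\bmod 4M&\text{if }a\ge M.\end{cases}$$
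As $t$ increases, the *position* $\sigma(t)$ runs alternately through the two *laps*
$$0,\dots,M-1,\;M,\dots,2M-1\qquad\text{and}\qquad 0,\dots,M-1,\;3M,\dots,4M-1.$$
Let $Q$ be the set of these $3M$ positions. Note that $\sigma(t)\equiv t\pmod{2M}$ and $\psi(t)\ge2t$. Also, $\psi(t+1)-\psi(t)$ equals $4$ if $\sigma(t)<M$ and $0$ otherwise.

A *state* is an integer vector $\mathbf t=(t_1,\dots,t_m)$ such that, with $t_0=0$,
$$t_i\in[\psi(t_{i-1}),\psi(t_{i-1}+1)]\qquad(1\le i\le m).$$
We call this interval the *window* of $t_i$. One lap of wheel $i-1$ thus forces two laps of wheel $i$. The zero vector is a state.

An ordered pair of positions is *compatible* if it equals $(\sigma(t),\sigma(t'))$ for some $t$ and some $t'\in[\psi(t),\psi(t+1)]$.

**Lemma 4.**

(a) The map $\mathbf t\mapsto(\sigma(t_i))_i$ is a bijection from states to sequences $(s_1,\dots,s_m)\in Q^m$ with $s_1\le4$ and all pairs $(s_{i-1},s_i)$ compatible.

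(b) If $\mathbf t$ is a state with $t_m<2^m$, then $\mathbf t+\mathbf e_i$ is a state for some $i$.

(c) If the images of states $\mathbf t,\mathbf t'$ differ in at most $k$ coordinates, then $|t_m-t'_m|\le8^k$.

*Proof.* (a) The position $\sigma(t_{i-1})$ determines the window of $t_i$ up to translation by a multiple of $4M$. The map $\sigma$ has period $4M$ and is injective on each window. So each such sequence lifts uniquely, one coordinate at a time.

(b) If every coordinate is at the top of its window, then $t_i\ge2t_{i-1}+2$ for all $i$, so $t_m\ge2^m$. Otherwise let $i$ be the last coordinate that is not at the top. If $i<m$, then $t_{i+1}=\psi(t_i+1)$, which stays in its window when $t_i$ increases by one.

(c) Let $d_i=|t_i-t'_i|$. Then $d_0=0$ and $d_i\le4d_{i-1}+4$. Let $j(i)$ count the differing positions among the first $i$. We show $d_i\le8^{j(i)}$ by induction. The recurrence gives $d_i\le8^{j(i-1)+1}$, which suffices if the $i$th positions differ. If they agree, then $2M$ divides $d_i$ and $d_i\le8^{k+1}<2M$, so $d_i=0$. ∎

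### 2.3 The graph

A *heavy* edge has weight uniform on $[1-2\delta,1]$. A *light* edge has weight uniform on $[-\delta,\delta]$. Both densities are $20k$. Put $P_1=\{\ell,\dots,2\ell-1\}$ and $P_2=\{3\ell,\dots,4\ell-1\}$.

- **Core vertices.** For $1\le i\le m$ and $s\in Q$ there is a vertex $(i,s)$, of level $i$ and position $s$. For $i\ge2$ and $b\in P_1\cup P_2$ there is also a twin $(i,4b)^*$, of level $i$ and position $4b$.
- **Conflicts.** Heavy edges join any two core vertices of the same level. They also join vertices of levels $i-1$ and $i$ whose positions are not compatible.
- **Contacts.** A light edge joins each twin $(i,4b)^*$ to $(i-1,b-1)$. The pair $(b-1,4b)$ is compatible, and the contacts form a matching. Let $\xi_{i,b}$ be $-2$ times the weight of this edge.
- **Tuners.** Each core vertex is joined by light edges to $\ell$ *fine* tuners and $200\ell/\delta$ *coarse* tuners. Each tuner is a new vertex and lies on its own cycle of $2k+2$ heavy edges.

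Each level has at most $14\ell$ vertices. The graph therefore has $O_k(m^3)$ vertices and maximum degree $O_k(m)$.

Call a core vertex $v$ *occupied* if $x_v=1$. When the sides of all cycle vertices are fixed,
$$F(x)=\text{const}+\sum_{v\text{ core}}h_vx_v-2\sum_{uv\text{ core edge}}w_{uv}x_ux_v, \tag{1}$$
where the *field* of $v$ is
$$h_v=\sum_{u\sim v,\ u\text{ core}}w_{uv}+\sum_{y\text{ tuner of }v}w_{vy}(1-2x_y).$$

We assume that the following events hold.

1. For each $i\ge2$ and $a\in\{1,2\}$, the numbers $\xi_{i,b}/(2\delta)$, $b\in P_a$, satisfy the conclusion of Lemma 3.
2. For each core vertex, so do its fine tuner weights divided by $\delta$.
3. For each core vertex, the absolute values of its coarse tuner weights sum to at least $44\ell$.

The sum in event 3 has mean $100\ell$. By Lemma 3 and Hoeffding's inequality, each of these $O(m^2)$ events fails with probability at most $2^{-4m}$. So all hold with probability at least $1-2^{-m}$. The rest of the proof is deterministic.

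**Lemma 5.** Given any target in $[-1,1]$ for each core vertex, the tuners can be placed so that every field is within $2\delta\,2^{-4m}$ of its target.

*Proof.* Fix $v$ and put its fine tuners on side 0. Since $v$ has at most $42\ell$ core neighbours, the amount that the coarse tuners must supply has absolute value at most $44\ell$. Place them one at a time, always moving the running sum in the direction of that amount. By event 3 the sum reaches or crosses it, and from then on the error is at most $\delta$.

Moving a set $I$ of fine tuners to side 1 changes $h_v$ by $-2\sum_{y\in I}w_{vy}$. By event 2, some $I$ cancels the remaining error to the stated accuracy. ∎

### 2.4 Making every counter step improving

Put $\gamma_i=\delta\,8^{-i}$ and $\varepsilon=\gamma_m/(2M)$. By event 1, for each $i\ge2$ and $a\in\{1,2\}$ we can *select* a subset of $P_a$ on which the $\xi_{i,b}$ have sum in $[2\gamma_i,3\gamma_i]$ and all partial sums in $[-2\delta,2\delta]$.

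Set $\zeta_{i,b}=\xi_{i,b}$ for selected indices. Set $\zeta_{i,b}=0$ for all other pairs $(i,b)$, including those with $i\in\{1,m+1\}$ or with $b$ not an integer.

At level 1, *enable* the vertices with positions $0,\dots,4$. At each level $i\ge2$, enable one vertex of each position $s$: the twin if $s=4b$ with $b$ selected, and $(i,s)$ otherwise. All other core vertices are *disabled*.

A cut *encodes* the state $\mathbf t$ if its occupied vertices are exactly the enabled vertices of level $i$ and position $\sigma(t_i)$, for $1\le i\le m$. In such a cut no conflict has both ends occupied. The quadratic term of (1) is then
$$J(\mathbf t)=\sum_{i=2}^m\ \sum_{b\in P_1\cup P_2}\zeta_{i,b}\,\mathbf 1[\sigma(t_{i-1})=b-1,\ \sigma(t_i)=4b].$$

**Lemma 6.** If $\mathbf t$ and $\mathbf t+\mathbf e_i$ are states, then $J(\mathbf t+\mathbf e_i)-J(\mathbf t)=g_i(t_i)$, where
$$g_i(t)=\zeta_{i,\,\sigma(t+1)/4}-\zeta_{i+1,\,\sigma(t)+1}.$$

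*Proof.* If $\sigma(t_{j-1})=b-1$ with $b\in P_1\cup P_2$, then the window of $t_j$ is $[4b-4,4b]$ modulo $4M$. So the indicator of $\zeta_{j,b}$ is 1 exactly when $\sigma(t_{j-1})=b-1$ and $t_j$ is at the top of this five-point window.

Consider levels $i-1$ and $i$. Before the step $t_i$ is not at the top, so they contribute nothing. After the step they can contribute only if $\sigma(t_i+1)=4b$ with $b\in P_1\cup P_2$. In that case the window contains both $4b-1$ and $4b$ modulo $4M$. This forces $\sigma(t_{i-1})=b-1$, so they contribute $\zeta_{i,b}$.

Now consider levels $i$ and $i+1$. Since both vectors are states, $t_{i+1}=\psi(t_i+1)$. This is the top of its window before the step and the bottom after it. So the contribution changes from $\zeta_{i+1,\sigma(t_i)+1}$ to zero. ∎

Define $\lambda_i:Q\to\mathbb R$ by $\lambda_i(0)=0$ and
$$\lambda_i(\sigma(t+1))=\lambda_i(\sigma(t))+\varepsilon-g_i(t)\qquad\text{whenever }\sigma(t+1)\ne0.$$
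This is well defined, because each nonzero position has a unique predecessor and $g_i(t)$ depends only on $\sigma(t)$ and $\sigma(t+1)$. Each value of $\lambda_i$ combines at most $2M$ copies of $\varepsilon$ with at most three selected partial sums. Hence $|\lambda_i|\le7\delta$.

We claim that whenever $\mathbf t$ and $\mathbf t+\mathbf e_i$ are states,
$$\lambda_i(\sigma(t_i+1))-\lambda_i(\sigma(t_i))+g_i(t_i)\ge\varepsilon. \tag{2}$$
Equality holds by definition unless the step completes a lap, which requires $i\ge2$. Over a full lap the differences of $\lambda_i$ cancel. The values of $g_i$ add up to one selected sum of level $i$, minus both selected sums of level $i+1$ if $i<m$. So for the last step of a lap, the left side of (2) is at least
$$2\gamma_i-6\gamma_{i+1}-(2M-1)\varepsilon\ \ge\ \gamma_i-(2M-1)\varepsilon\ \ge\ \varepsilon .$$
This proves (2). As in [8], one lap at level $i$ pays for two laps at level $i+1$.

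Apply Lemma 5 with target $\frac12+\lambda_i(s)$ for the enabled vertex of level $i$ and position $s$, and target $-\frac12$ for disabled vertices. For large $m$ the errors are at most $\varepsilon/4$. Colour each cycle alternately, consistently with the side of its tuner.

Call a cut *valid* if its cycles are coloured in this way and it encodes a state. By (1), Lemma 6 and (2), passing from the valid cut for $\mathbf t$ to the one for $\mathbf t+\mathbf e_i$ is a swap with gain at least $\varepsilon/2$.

### 2.5 Improving moves preserve validity

**Lemma 7.** If $x$ is valid, $x'$ is not, and they differ in at most $k$ vertices, then $F(x')<F(x)$.

*Proof.* Define
$$\begin{aligned}F_0={}&\#\{\text{cut cycle edges}\}+\tfrac12\#\{\text{occupied enabled vertices}\}\\&-\tfrac12\#\{\text{occupied disabled vertices}\}-\#\{\text{conflicts with both ends occupied}\}.\end{aligned}$$
A level with $j$ occupied vertices contributes at most $j/2-\binom j2\le\frac12$, counting its internal conflicts. It contributes $\frac12$ only if it has exactly one occupied vertex and that vertex is enabled. By Lemma 4(a), $F_0$ is therefore maximal exactly when all cycles are alternately coloured and the cut encodes a state.

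A cycle cannot change to its other alternating colouring in $k$ flips. So $x$ maximizes $F_0$ and $x'$ does not. Since $2F_0$ is an integer, $F_0(x')\le F_0(x)-\frac12$.

Pass from $x$ to $x'$ by changing the core first, using (1), and the cycles afterwards.

- A changed core vertex has field within $8\delta$ of its coefficient in $F_0$. It meets at most one contact, whose term has absolute value at most $2\delta$.
- No conflict has both ends occupied in $x$. Each one that does in $x'$ costs $2w\ge1$.
- A changed cycle vertex meets two heavy edges, each within $2\delta$ of 1, and at most one light edge.

Hence $F(x')-F(x)\le F_0(x')-F_0(x)+10k\delta\le-\frac14$. ∎

**End of the proof.** Start from the valid cut that encodes the zero state. Balance it by adding isolated vertices. Their number is $O(m^2)$ and does not depend on the weights. We ignore their sides in the definition of validity.

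By Lemma 7, every execution of $k$-FLIP or SWAP stays among valid cuts. By Lemma 4(b), an improving swap exists as long as $t_m<2^m$. By Lemma 4(c), each move changes $t_m$ by at most $8^k$. So every execution takes at least $2^m/8^k$ steps. ∎

**Remark.** The initial cut depends on the weights. If one long execution of $k$-FLIP suffices, it can start from the fixed cut $x=0$. Colouring the cycles and then occupying the vertices $(i,0)$ is a sequence of improving single flips that reaches our initial cut.

## 3. Proof of Theorem 2

A *run* is an initial cut together with a sequence of single flips. It is *$\varepsilon$-flat* if every flip has gain in $(0,\varepsilon]$. The gain from flipping $v$ at $x$ is $(1-2x_v)H_v(x)$, where $H_v(x)=\sum_{u\sim v}w_{uv}(1-2x_u)$.

If an $\varepsilon$-flat run flips $v$ at the cuts $x$ and $x'$, then $|H_v|\le\varepsilon$ at both. Therefore
$$\Big|\sum_{u\sim v}w_{uv}(x'_u-x_u)\Big|\le\varepsilon. \tag{3}$$
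If these are consecutive flips of $v$, then $H_v$ changes sign, so $x'_u\ne x_u$ for some neighbour $u$.

Pairing flips in this way is due to Etscheid and Röglin [7]. The proofs in [5, 7] look for many linearly independent constraints of the form (3). We instead assemble the run along a binary tree, and gain from a constraint in every subtree where it is new. When two subtrees both constrain a vertex, we condition on that vertex's weights, at only polynomial cost. This accounting was suggested by the entropy bound for priority encoding [1].

### 3.1 Choosing the tree

An *arc* of a word is a pair of consecutive occurrences of one letter. A *bracketing* is an ordered full binary tree whose leaves are the indices of the word, in order. An arc is a *cherry* if the smallest subtree containing its ends contains no other occurrence of its letter. Distinct cherries have disjoint ends.

**Lemma 8.** Every word of length $L\ge4$ over $n$ letters has a bracketing with at least $\dfrac{L-3n}{4(1+\log\log L)}$ cherries.

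*Proof.* Let gap $g$ lie between indices $g$ and $g+1$. A linear order on the gaps defines a bracketing: split at the largest gap and recurse. Rank each arc by the largest gap it contains. An arc that ranks below each adjacent arc of the same letter is a cherry. Indeed, the subtree split at its largest gap extends on each side only until it meets a larger gap.

Call three consecutive arcs of one letter *turning* if the middle one ranks above both others or below both others. In the sequence of ranks for one letter, local minima (including those at the ends) and local maxima alternate. So the number of cherries is at least half the number of turning triples.

There are at least $L-3n$ triples. It therefore suffices to find at most $2(1+\log\log L)$ orders such that every triple turns in one of them.

Let $h(g)$ be the exponent of 2 in $g$. For each integer $0\le j\le\log\log L$ and each sign, order the gaps lexicographically by
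$$\big(\lfloor h(g)/2^j\rfloor,\ \pm g\big).$$
Given a triple, let $h_1,h_2,h_3\le\log L$ be the maxima of $h$ on its three arcs. The function $h$ has a unique maximizer on any interval, so $h_1\ne h_2$ and $h_2\ne h_3$. If the three values are not monotone, the triple turns for $j=0$.

Otherwise let $j$ be the highest binary digit in which $h_1$ and $h_3$ differ. Then $\lfloor h_1/2^j\rfloor$ and $\lfloor h_3/2^j\rfloor$ differ by one, and $\lfloor h_2/2^j\rfloor$ equals exactly one of them. Changing the sign thus reverses exactly one of the two comparisons involving the middle arc. So the triple turns for one of the two signs. ∎

We may assume that $n$ is large. Put
$$\Lambda=2+\lceil\log\log n\rceil,\qquad L=35\Lambda n,\qquad A=1000\,n^3(4\Delta)^{35\Lambda}.$$
Since $L\le n^2$, the word of flipped vertices in any run of length $L$ has a bracketing with at least $8n$ cherries.

Given $S\subseteq V$, call a cherry with letter $v$ *$S$-good* if $v\in S$ and some neighbour $u\notin S$ of $v$ is on different sides at the cherry's two ends.

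**Proposition 9.** Fix $S\subseteq V$ and $\varepsilon>0$. The probability that some $\varepsilon$-flat run of length $L$ has a bracketing with at least $n$ cherries that are $S$-good is at most $8n^2A\phi\varepsilon+2^{-n}$.

### 3.2 Proof of Proposition 9

Condition on the weights of all edges that do not join $S$ to $V\setminus S$. The remaining weights form independent blocks $W_v=(w_{uv}:u\sim v,\ u\notin S)$, one for each $v\in S$. Write $W_C=(W_v)_{v\in C}$.

Put $p=2\phi\varepsilon$ and $K=1/(Ap)$. The claimed bound is $4n^2/K+2^{-n}$, so we may assume $K\ge n$.

**Records.** Let $v_1,\dots,v_q\in S$. A *link* is a triple $(u,i,j)$, where $u\in V$ and $i<j$ are consecutive elements of $\{a:v_a\sim u\}$. There are at most $q\Delta$ links.

A *record* $T$ of size $|T|=q$ consists of such a word, a bracketing of it, and a symbol in $\{-1,0,1\}$ on each link. The symbol will describe the change in $x_u$, but the set of records does not depend on the weights. If $q>1$, then $T$ is determined by its left and right subrecords $T_1,T_2$ and the symbols on the links that cross between them.

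Suppose $v_i=v_j=v$ with $i<j$. For $u\sim v$, let $a_{ij}(u)$ be the sum of the symbols on the links of $u$ between $i$ and $j$. Let $R(T)$ be the set of vertices $v$ that have such a pair with $a_{ij}(u)\ne0$ for some $u\notin S$. Then $R(T_1)\cup R(T_2)\subseteq R(T)$. Define
$$C(T)=R(T_1)\cap R(T_2),\qquad N(T)=R(T)\setminus\big(R(T_1)\cup R(T_2)\big).$$
For $v\in N(T)$, take the first pair $(i,j)$ that witnesses $v\in R(T)$. Let $\mathcal E(T,v)$ be the event
$$\Big|\sum_{u\sim v}a_{ij}(u)w_{uv}\Big|\le\varepsilon.$$
This event depends only on $W_v$. It has probability at most $p$, since some coordinate of $W_v$ has a nonzero integer coefficient.

**A weighted count of records.** Put $\pi(\pm1)=1/(4\Delta)$ and $\pi(0)=1-1/(2\Delta)$. By induction on size we define random variables $f_T\ge0$, together with
$$\mu_q=\sum_{|T|=q}\mathbb Ef_T,\qquad Z_{q,C}=\sum_{|T|=q}\mathbb E[f_T\mid W_C],\qquad 
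\kappa_{q,C}=\frac{\mathbf 1[Z_{q,C}\le K^{|C|}\mu_q]}{(nK)^{|C|}}$$
for $C\subseteq S$. If $|T|=1$, put $f_T=1$. Otherwise put
$$f_T=f_{T_1}\,f_{T_2}\;\kappa_{|T_2|,C(T)}\prod_{\text{crossing links}}\pi(\text{symbol})\prod_{v\in N(T)}\frac{\mathbf 1[\mathcal E(T,v)]}{p}. \tag{4}$$
By induction, $f_T$ depends only on $W_{R(T)}$.

**The total weight is small.** We claim that
$$\mu_q\le(4en)^q. \tag{5}$$
The last product in (4) is independent of the other factors and has mean at most 1. For fixed $T_1$ and $T_2$, the products of $\pi$ sum to 1 over all choices of crossing symbols. Hence
$$\mu_q\le\sum_{q_1+q_2=q}\ \sum_{|T_1|=q_1}\ \sum_{|T_2|=q_2}\mathbb E\big[f_{T_1}f_{T_2}\,\kappa_{q_2,\,R(T_1)\cap R(T_2)}\big].$$

Fix $T_1$ and $C$, and consider the records $T_2$ with $R(T_1)\cap R(T_2)=C$. For each of them, $f_{T_1}$ and $f_{T_2}$ are independent given $W_C$. Their terms therefore sum to at most
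$$\mathbb E\big[\mathbb E[f_{T_1}\mid W_C]\;Z_{q_2,C}\,\kappa_{q_2,C}\big]\le n^{-|C|}\mu_{q_2}\,\mathbb Ef_{T_1}.$$
Since $\sum_Cn^{-|C|}\le e$, we obtain $\mu_q\le e\sum_{q_1+q_2=q}\mu_{q_1}\mu_{q_2}$. Now $\mu_1\le n$, and there are at most $4^q$ bracketings with $q$ leaves. This proves (5).

**The truncations rarely matter.** Let $\mathcal G$ be the event that $Z_{q,C}\le K^{|C|}\mu_q$ for all $q\le2n$ and all $C\subseteq S$. We have $\mathbb EZ_{q,C}=\mu_q$ and $Z_{q,\emptyset}=\mu_q$. Markov's inequality gives
$$\Pr[\mathcal G\text{ fails}]\le2n\big((1+1/K)^n-1\big)\le4n^2/K. \tag{6}$$

**A flat run gives a record of large weight.** Suppose that $\mathcal G$ holds and that a run as in the proposition exists. Choose $n$ of its $S$-good cherries and keep only their $2n$ ends, with the induced bracketing. On each link $(u,i,j)$, write the change in $x_u$ between the $i$th and $j$th retained flips. This gives a record $T$ of size $2n$.

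Expand (4) over all internal nodes of $T$. All its indicators equal 1, by (3) and $\mathcal G$. We bound the remaining factors.

Each link crosses at exactly one node. A link of $u$ with a nonzero symbol spans a flip of $u$, and different links of $u$ span different flips. So at most $L$ symbols are nonzero, and the factors $\pi$ multiply to at least
$$(4\Delta)^{-L}\big(1-\tfrac1{2\Delta}\big)^{2n\Delta}\ge(4\Delta)^{-L}4^{-n}.$$

Let $\nu$ be the sum of $|N(\cdot)|$ over all internal nodes. At the node that joins the ends of a chosen cherry, its letter occurs exactly once in each child. As the cherry is $S$-good, that letter belongs to $N(\cdot)$ at this node. Thus $\nu\ge n$.

At every internal node $T'$,
$$|R(T')|=|R(T'_1)|+|R(T'_2)|-|C(T')|+|N(T')|,$$
and $R$ is empty at the leaves. So the sum of $|C(\cdot)|$ over all internal nodes is $\nu-|R(T)|\le\nu$.

Since $pnK=n/A\le1$, we conclude that
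$$f_T\ge(4\Delta)^{-L}4^{-n}(pnK)^{-\nu}\ge\Big(\frac{A}{4n(4\Delta)^{35\Lambda}}\Big)^n=(250\,n^2)^n.$$
By (5) and Markov's inequality, the probability that some record of size $2n$ has this much weight is at most $(16e^2/250)^n\le2^{-n}$. Together with (6), this proves Proposition 9. ∎

### 3.3 End of the proof

Choose $S\subseteq V$ uniformly at random, independently of the weights. Suppose an $\varepsilon$-flat run of length $L$ exists. Fix one, together with a bracketing and exactly $8n$ of its cherries.

By the observation after (3), each of these cherries is $S$-good with probability at least $\frac14$. The number of good ones is at most $8n$ and has mean at least $2n$. So it is at least $n$ with probability at least $\frac17$. Proposition 9 gives
$$\Pr[\text{some run of length }L\text{ is }\varepsilon\text{-flat}]\le56\,n^2A\phi\varepsilon+7\cdot2^{-n}.$$

The total gain of an execution is at most $n^2$. If $\tau\ge jL$, then some block of $L$ consecutive flips is $(n^2/j)$-flat. Also $\tau<2^n$, since no cut is visited twice. Therefore
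$$\mathbb E\,\tau\le L\Big(1+\sum_{j=1}^{2^n}\Big(\frac{56\,n^4A\phi}{j}+7\cdot2^{-n}\Big)\Big)=O\big(\phi\,\Lambda\, n^9(4\Delta)^{35\Lambda}\big),$$
where we used $\phi\ge\frac12$. Since $\Lambda=O(\log\log n)$, this proves Theorem 2. ∎
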